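\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\allowdisplaybreaks
\begin{document}

\title{Lebesgue's density theorem on Wiener spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every centred Gaussian measure on a separable Banach space is carried by a
continuously embedded Banach space whose balls satisfy Lebesgue's density theorem. The change of
norm is necessary: the theorem fails for Brownian and fractional Brownian motion in the uniform
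norm, and whenever the small ball function lies between two explicit extreme rates.
\end{abstract}
\maketitle

\section{Introduction}

Let $\gamma$ be a centred Gaussian measure on a separable Banach space $(E,\|\cdot\|)$, with
infinite dimensional Cameron--Martin space $\cH$. Denote by $B(x,r)$ the closed balls of $E$ and by
\[
\varphi(r)=-\log\gamma(B(0,r))
\]
the small ball function. We say that \emph{the density theorem holds in $E$} if, for every Borel
set $A$,
\begin{equation}\label{dens}
\lim_{r\to0}\gamma\big(A\,|\,B(x,r)\big)=1_A(x)\quad\text{for $\gamma$--a.e. }x.
\end{equation}

In \cite{p79}, \cite{p81}, Preiss constructed Gaussian measures on a Hilbert space for which
\eqref{dens} fails, and in \cite{prt} the failure is made uniform in $x$. The positive results
require a fast decay of the eigenvalues $c_k$ of the covariance. If $\sup_k c_{k+1}/c_k<1$, then
\eqref{dens} holds in measure \cite{pt}. Ti\v{s}er \cite{t} proved the following statement, which
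we shall use.

\smallskip
\noindent{\bf (T)} \emph{If $E$ is a Hilbert space and, for some $\alpha>\frac52$, one has
$c_{k+1}<k^{-\alpha}c_k$ for all $k$, then the density theorem holds in $E$.}
\smallskip

These papers, and the recent preprint \cite{recent}, are set in Hilbert space. Condition
\eqref{dens} is also the usual hypothesis for nearest neighbour methods with functional data
\cite{cg}.

We address two questions for which we know of no answer in the literature. Does the density theorem
hold for Wiener measure on $C[0,1]$? If not, can it be restored by another norm whose balls still
shrink to their centres in $E$? A weaker norm can always be obtained from (T), but its balls need
not even be bounded in $E$.

Our approach has some resemblance to the method of Millet and Sanz-Sol\'e \cite{ms}. They approximate a fractional
Brownian path by elements of $\cH$, conditioning on finitely many increments of the underlying
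Brownian motion; this amounts to an orthogonal projection of the kernel. Second order terms are then
split by Gaussian integration by parts, and the trace term is identified with a second moment of
the approximation. In the present setting, choose $\xi_k\in E^*$, $k\ge1$, forming an orthonormal
basis of the closure of $E^*$ in $L^2(\gamma)$, and let $(e_k)$ be the corresponding basis of $\cH$.
The projections are
\begin{equation}\label{proj}
x(n)=\sum_{k\le n}x_ke_k,\qquad x_k=\xi_k(x),
\end{equation}
and $\|x-x(n)\|\to0$ a.e. We compare conditioning on a ball with conditioning on $x(n)$.

Theorem \ref{t1} answers the second question positively, for every $\gamma$. We build a norm
stronger than $\|\cdot\|$ whose balls imitate \eqref{proj}: as $r$ decreases, they fix the
coordinates one after the other, as fast as we please. This is forced by constraints on very long
blocks of later coordinates. Those constraints have a tiny probability, yet a hypercontractive
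estimate shows that they do not affect densities.

Theorem \ref{t2} answers the first question negatively. More generally, the density theorem implies
that
\begin{equation}\label{gap}
\text{either}\quad\varphi(r)=O(|\log r|^2),\qquad\text{or}\quad
\varphi(r)\ge\exp(r^{-c})\ \text{ for some $c>0$ and all small $r$}.
\end{equation}
Here we replace $x(n)$ by another Cameron--Martin approximation, the barycentre of $B(x,r)$. The
trace term no longer equals the second moment, and their difference is the variance lost in passing
from $x$ to a random point of $B(x,r)$. Randomly centred balls and the concentration of their
measure were studied by Dereich and Lifshits \cite{dl}. Our differentiation with respect to the
radius is modelled on Eldan's stochastic localization \cite{e}, and the covering argument at the
end of Proposition \ref{p3} is that of Kuelbs and Li \cite{kl}. Both cases of \eqref{gap} occur; we
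do not classify the norms within each of them. Three technical lemmas are deferred to the Appendix.

We write $\gamma_n$ for the standard Gaussian measure on $\R^n$ and $|\cdot|$ for the Euclidean
norm. Anderson's inequality, log-concavity and the other basic properties of Gaussian measures can
be found in \cite{b}. Recall also (see \cite{l}) that if a probability $\mu$ has a log-concave
density with respect to $\gamma_n$, then, for smooth $f$, $1$--Lipschitz $U$ and $a\ge0$,
\begin{equation}\label{conc}
\operatorname{Var}_\mu f\le\int|\nabla f|^2d\mu,\qquad
\mu\Big(U\ge\int U\,d\mu+a\Big)\le e^{-a^2/2}.
\end{equation}
The value of a constant $C$ may change from line to line.

\section{Renorming result}

This section is devoted to the following theorem.

\begin{thm}\label{t1}
There exists a separable Banach space $(E_1,\|\cdot\|_1)$, with $E_1\subset E$,
$\|\cdot\|\le\|\cdot\|_1$ and $\gamma(E_1)=1$, in which the density theorem holds.
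\end{thm}

Using a countable base of the target, we deduce that every measurable map from $E_1$ to a separable
metric space is approximately continuous a.e. This applies to solutions of It\^o equations and to
the enhanced fractional Brownian motion.

We first define the norm. By means of the coordinates $x_k$, we identify $\gamma$ with the standard
Gaussian measure on $\R^\N$. For fixed $x$, let $P_x$ be the law of $z=y-x$, where $y$ has law
$\gamma$. Set $\lambda_k=2^{-k^2}$ and
\[
\ell(z)^2=\sum_{k\ge1}\lambda_k^2z_k^2,\qquad \ell_K(z)^2=\sum_{k\le K}\lambda_k^2z_k^2,\qquad
h_x(t)=P_x(\ell\le t).
\]
Statement (T) applies to the norm $\ell$. If $\ell(x)<\infty$, the function $h_x$ is continuous,
vanishes at $0$ and is positive on $]0,\infty[$.

Let $\theta=0.99$. For integers $0=n_0<n_1<\cdots$ chosen below, put $I_i=\,]n_{i-1},n_i]\cap\N$,
$L_i=\sqrt{\log n_i}$ and
\begin{equation}\label{norm}
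u_i(z)=\frac1{2L_i}\max_{k\in I_i}|z_k|,\qquad
N(z)=\sup_{i\ge1}\theta^i\big(u_i(z)+\ell(z)\big),\qquad V_r=\{N\le r\}.
\end{equation}
Fix integers $b_j$ such that
\begin{equation}\label{bj}
\gamma\big(\|x-x(b_j)\|>\theta^{j+2}/3\big)\le2^{-j}.
\end{equation}
Suppose that $n_0,\dots,n_{j-1}$ have been chosen. Take $\tau_j>0$ so small that
$5\tau_j\le\min(\theta^{j+2}/100,\lambda_{n_{j-1}+3})$ and
\begin{equation}\label{tau}
\ell(z)\le5\tau_j\ \Longrightarrow\ \max_{i<j}u_i(z)\le\theta^{j+3}
\ \text{ and }\ \Big\|\sum_{k\le b_j}z_ke_k\Big\|\le\theta^{j+2}/3 .
\end{equation}
Then take $n_j\ge2n_{j-1}+3$ so large that, with probability at least $1-2^{-j}$,
\begin{equation}\label{nj}
\#\{k\in I_j:\ L_j\le x_k\le L_j+1\}\ge\frac{\sqrt{n_j}}{L_j^2},\qquad
h_x(\tau_j/2)\ge j\exp\big(-\tau_jn_j^{0.01}\big).
\end{equation}
This is possible. Indeed, the first quantity is binomial, with mean at least $\sqrt{n_j}/(CL_j)$,
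while $h_x(\tau_j/2)$ is a.e.\ positive and does not depend on $n_j$.

We call $x$ \emph{typical} if \eqref{nj} holds for large $j$, if
$|x_k|\le\frac32\sqrt{\log k}$ and $x_1^2+\dots+x_k^2\le2k$ for large $k$, and if
\begin{equation}\label{free}
\sum_i\sum_{k\in I_i}P_x\big(|z_k|>2L_i/\theta\big)<\infty .
\end{equation}
The series has expectation at most $2\sum_in_i^{1-\theta^{-2}}<\infty$. Thus, by the Borel--Cantelli
lemma and the law of large numbers, a.e.\ $x$ is typical. Since $2\theta^3>1.9$, for typical $x$ and
large $i$ we have
\begin{equation}\label{one}
P_x\big(|z_k|>2\theta^3L_i\big)\le2n_i^{-0.08},\qquad k\in I_i.
\end{equation}

A \emph{cylinder of rank $K\ge5$ and radius $t\in[\lambda_{K-1},\lambda_{K-2}]$} is a set
\[
\cC=\big\{z:\ \ell_K(z)\le t,\ \ |z_k|\le2v_iL_i\ \text{ for all $i\in J$ and $k\in I_i$, $k>K$}\big\},
\]
where $J$ has at most four elements and $v_i\in[\theta^3,2]$. Indices with $n_i\le K$ impose no
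constraint and are removed from $J$. The theorem rests on two propositions.

\begin{prop}\label{p1}
Let $A$ be a Borel set. For a.e.\ $x\notin A$, the supremum of $\gamma(A\,|\,x+\cC)$ over all
cylinders of rank $K$ tends to $0$ as $K\to\infty$.
\end{prop}

\begin{prop}\label{p2}
Let $x$ be typical. For large $j$ and all $r\in\,]\theta^{j+2},\theta^{j+1}]$:

(i) $P_x(V_r)>0$ and $P_x(\ell>\tau_j\,|\,V_r)\le2/j$;

(ii) $V_r\cap\{0<\ell\le\tau_j\}$ is covered by countably many cylinders of rank larger than
$n_{j-1}$, whose $P_x$--measures add up to at most $6P_x(V_r)$.
\end{prop}

We start with two lemmas. The sections of a cylinder $\cC$ in any coordinate direction are symmetric
intervals. Conditioning on the other coordinates, we therefore obtain, for all $k$ and $R$,
\begin{equation}\label{sect}
P_x(|z_k|>R\,|\,\cC)\le P_x(|z_k|>R).
\end{equation}

\begin{lemma}\label{l1}
Let $x$ be typical. For large $K$ and all $t,\eta>0$,
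\begin{equation}\label{dil}
P_x\big(\ell_K\le(1+\eta)t\big)\le e^{2\eta K}P_x(\ell_K\le t).
\end{equation}
Moreover, $P_x(\ell\le t\,|\,\cC)\to1$ as $K\to\infty$, uniformly over the cylinders $\cC$ of rank
$K$, where $t$ is the radius of $\cC$.
\end{lemma}

\begin{proof}
In $\R^K$ we have
\[
\tfrac12|x+z|^2-\tfrac12|x+(1+\eta)z|^2\le-\eta\big(\la x,z\ra+|z|^2\big)\le\eta|x|^2/4\le\eta K/2 .
\]
The dilation by $1+\eta$ has Jacobian at most $e^{\eta K}$, and \eqref{dil} follows.

By \eqref{dil}, $P_x(\ell_K\le(1-K^{-2})t\,|\,\cC)\to1$. By \eqref{sect}, the conditional
probability that $|z_k|\le k$ for all $k>K$ also tends to $1$. On the latter event, for large $K$,
$\ell-\ell_K\le\sum_{k>K}k\lambda_k\le K^{-2}\lambda_{K-1}\le K^{-2}t$.
\end{proof}

For $r\in\,]\theta^{j+2},\theta^{j+1}]$ and $s,t\in\,]0,5\tau_j]$, put $v_i=r\theta^{-i}-s$ and
\[
Q(t,s)=\{z:\ \ell(z)\le t,\ u_i(z)\le v_i\ \text{ for all }i\ge1\}.
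\]
Notice that $Q(t,t)\subset V_r$. Since $s\le r/100$,
\begin{equation}\label{vi}
\theta^{j+3-i}\le v_i\le\theta^{j+1-i}.
\end{equation}
Define $K=K(t)$ by $\lambda_{K-1}<t\le\lambda_{K-2}$, so that $K\ge n_{j-1}+5$. Let $\cC(t,s)$ be
the cylinder of rank $K$ and radius $t$ with levels $v_j,\dots,v_{j+3}$. Set
$p_k(s)=P_x(|z_k|\le2v_iL_i)$ for $k\in I_i$, $j\le i\le j+3$, and $p_k(s)=1$ for all other $k$.

\begin{lemma}\label{l2}
Let $x$ be typical. Then $Q(t,s)\subset\cC(t,s)$ and, as $j\to\infty$, uniformly in $r,s,t$,
\begin{equation}\label{prod}
P_x(Q(t,s))\sim P_x(\cC(t,s))\sim h_x(t)\prod_{k>K(t)}p_k(s).
\end{equation}
\end{lemma}

\begin{proof}
The inclusion is clear. The second equivalence follows from independence and from Lemma \ref{l1}
applied with $J=\emptyset$.

For the first one, we condition on $\cC(t,s)$ and go through the constraints defining $Q(t,s)$. By
Lemma \ref{l1}, $\ell\le t$ with probability tending to $1$. On this event, the constraints with
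$i<j$ hold by \eqref{tau} and \eqref{vi}. So do those on the remaining coordinates $k\le K-2$,
because $|z_k|\le t/\lambda_k\le1$. The coordinates $K-1$ and $K$ belong to blocks $i\ge j$; by
\eqref{sect} and \eqref{one}, their constraints hold with probability tending to $1$. For $k>K$,
the constraints with $i\le j+3$ are part of $\cC(t,s)$. For $i\ge j+4$ we have $v_i\ge1/\theta$,
and we conclude by \eqref{sect} and \eqref{free}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p1}]
Say that a cylinder is \emph{discrete} if $t=\lambda_{K-2}(1+1/K)^{-m}$ for an integer $m\ge0$ and
each $v_i$ is a multiple of $n_i^{-2}$. Rounding up its parameters, we include any cylinder in a
discrete one of the same rank. For typical $x$ and large $K$, this multiplies its measure by a
bounded factor: at most $e^2$ for the radius, by \eqref{dil}, and at most
$(1+4L_in_i^{-2})^{n_i}$ for each $i\in J$, by \eqref{one}. Hence it suffices to consider discrete
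cylinders.

Let $\cC$ be discrete with $\max J=i$, and let $\cC'$ be obtained by removing $i$ from $J$. Put
$D=\{k\in I_i:k>K\}$. The measures $\gamma(\cdot\,|\,x+\cC)$ and $\gamma(\cdot\,|\,x+\cC')$ are both
products over $D$ and $D^c$. They have the same factor on $D^c$, which depends only on
$(x_k)_{k\notin D}$. Fix these coordinates of $x$, and let $f:\R^D\to[0,1]$ be the integral of $1_A$
with respect to that factor. Then $\gamma(A\,|\,x+\cC)$ is the Gaussian average of $f$ over the cube
with centre $(x_k)_{k\in D}$ and half-side $2v_iL_i$, whereas $\|f\|_2^2\le\gamma(A\,|\,x+\cC')$. By
Lemma \ref{a1} and Fubini's theorem, for large $i$ the set of those $x$ with
$\max_{k\in I_i}|x_k|\le\frac32L_i$ which violate
\begin{equation}\label{remove}
\gamma(A\,|\,x+\cC)\le4\,\gamma(A\,|\,x+\cC')^{1/2}
\end{equation}
has measure at most $2^{-n_i^{1/20}}$.

The number of discrete cylinders with $\max J=i$ is bounded by a fixed power of $n_i$. Indeed,
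$K<n_i$, there are $O(K^2)$ radii, and there are at most four pairs $(l,v_l)$, with $l\le i$. By the
Borel--Cantelli lemma, for a.e.\ $x$ the inequality \eqref{remove} holds for all of them as soon as
$i$ is large. When $K$ is large, every element of $J$ is large. At most four applications of
\eqref{remove} then give
\[
\gamma(A\,|\,x+\cC)\le16\,\gamma\big(A\,|\,x+\{\ell_K\le t\}\big)^{1/16}.
\]
By Lemma \ref{l1} and (T), the right-hand side tends to $0$ for a.e.\ $x\notin A$, uniformly in
$t\in[\lambda_{K-1},\lambda_{K-2}]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
(i) Write $\tau,n,L$ for $\tau_j,n_j,L_j$. The definition of $V_r$ and \eqref{prod} yield
\[
P_x(V_r\cap\{\ell>\tau\})\le\prod_kp_k(\tau),\qquad
P_x(V_r)\ge P_x\big(Q(\tfrac\tau2,\tfrac\tau2)\big)\ge\tfrac12h_x(\tfrac\tau2)\prod_kp_k(\tfrac\tau2).
\]
Let $k\in I_j$ satisfy $L\le x_k\le L+1$. By \eqref{vi}, $p_k(\frac\tau2)-p_k(\tau)$ is at least the
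probability that $z_k$ lies in a certain subinterval of $[-1.98L,-1.9L]$ of length $\tau L$. On that
interval $|x_k+z_k|\le0.98L$. Hence this probability is at least $\frac13\tau Ln^{-0.4802}$. Using
\eqref{nj} and the inequality $a/b\le e^{a-b}$ for $0<a\le b\le1$, we obtain, for large $j$,
\[
\prod_k\frac{p_k(\tau)}{p_k(\tau/2)}\le\exp\Big(-\frac{\tau n^{0.0198}}{3L}\Big)
\le\exp(-\tau n^{0.01})\le\frac{h_x(\tau/2)}j .
\]
This proves (i).

(ii) Choose $t_m\downarrow0$ with $h_x(t_m)=2^{-m}$. Separating the first coordinate from the
others, we see that
\[
\frac{h_x(t/5)}{h_x(t)}\le\frac{P_x(\lambda_1|z_1|\le t/5)}{P_x(\lambda_1|z_1|\le t/2)}
\longrightarrow\frac25\qquad(t\to0).
\]
Thus $t_{m-1}\le5t_m$ for large $m$. Consider the indices $m$ with $t_m<\tau_j$. A point of $V_r$
with $t_m<\ell\le t_{m-1}$ belongs to $Q(t_{m-1},t_m)$, so the cylinders $\cC(t_{m-1},t_m)$ cover
$V_r\cap\{0<\ell\le\tau_j\}$. On the other hand, the sets
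\[
S_m=Q(t_m,t_m)\setminus Q(t_{m+1},t_m)
\]
are disjoint subsets of $V_r$. For large $j$ we have $K(t_{m+1})-K(t_{m-1})\le1$, and by
\eqref{one} each factor $p_k$ tends to $1$, uniformly. Therefore \eqref{prod} gives
$P_x(\cC(t_{m-1},t_m))\sim4P_x(S_m)$ as $j\to\infty$, uniformly in $r$ and $m$. It remains to sum
over $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $A$ be a Borel set. By Proposition \ref{p2}, for typical $x$, large $j$ and
$r\in\,]\theta^{j+2},\theta^{j+1}]$,
\[
\gamma(A\,|\,x+V_r)\le\frac2j+6\sup\big\{\gamma(A\,|\,x+\cC):\ \cC\text{ of rank}>n_{j-1}\big\}.
\]
Proposition \ref{p1}, applied to $A$ and to its complement, yields
\begin{equation}\label{densN}
\lim_{r\to0}\gamma(A\,|\,x+V_r)=1_A(x)\quad\text{a.e.}
\end{equation}

For $x\in E$, set $\|x\|_1=\max(\|x\|,N(x))$. The function $N$ is lower semicontinuous on $E$, so
$\{\|\cdot\|_1<\infty\}$ is a Banach space. Let $E_1$ be the closed linear span of the $e_k$ in this
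space. Being separable and continuously embedded, $E_1$ is a Borel subset of $E$, and its Borel sets
are Borel in $E$. For typical $x$ the sequence $u_i(x)$ is bounded and $\ell(x)<\infty$, whence
$N(x-x(n))\to0$. Thus $\gamma(E_1)=1$.

We finally compare the balls of $E_1$ with the sets $x+V_r$, which contain them. Let
\[
A_m=\{y:\ \|y-y(b_j)\|\le\theta^{j+2}/3\ \text{ for all }j\ge m\}.
\]
By \eqref{bj}, $\bigcup_mA_m$ has full measure. If $x,y\in A_m$, $j\ge m$ and $\ell(y-x)\le\tau_j$,
then $\|y-x\|\le\theta^{j+2}$, by \eqref{tau}. Hence \eqref{densN} for $A_m$ and Proposition
\ref{p2}(i) show that, for a.e.\ $x\in A_m$,
\[
\lim_{r\to0}\gamma\big(\{y:\|y-x\|_1\le r\}\,|\,x+V_r\big)=1 .
\]
Together with \eqref{densN}, this proves the theorem.
\end{proof}

\section{Obstruction result}

We now show that the density theorem fails for the usual norms.

\begin{thm}\label{t2}
Let $\varepsilon>0$.

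(i) Assume that
\begin{equation}\label{hyp}
\limsup_{r\to0}\frac{\varphi(r)}{|\log r|^2}=\infty,\qquad
\liminf_{r\to0}\frac{\log\log\varphi(r)}{|\log r|}=0 .
\end{equation}
There exist a compact set $M$ with $\gamma(M)>1-\varepsilon$ and radii $r_j\to0$ such that
$\gamma(M\,|\,B(x,r_j))\to0$ for a.e.\ $x$.

(ii) If $\varphi(r)\asymp r^{-\alpha}|\log r|^\beta$ for some $\alpha>0$, $\beta\in\R$, then $M$ can
be chosen so that $\lim_{r\to0}\gamma(M\,|\,B(x,r))=0$ for a.e.\ $x$.
\end{thm}

For a fractional Brownian motion with Hurst parameter $H\in\,]0,1[$, one has
$\varphi(r)\asymp r^{-1/H}$ in the uniform norm, and $\varphi(r)\asymp r^{-1/(H-\kappa)}$ in the
H\"older norm of order $\kappa<H$ (see \cite{ls}). Thus (ii) applies to these norms and to all
equivalent ones; the case $H=\frac12$ is Wiener measure. Neither condition in \eqref{hyp} can be
dropped. For the first, geometrically decaying eigenvalues give $\varphi(r)\asymp|\log r|^2$, and
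\eqref{dens} holds in measure by \cite{pt}. For the second, apply Theorem \ref{t1} to Wiener measure.

Multiplying the norm by a constant, we may assume that $\|h\|\le|h|_\cH$ on $\cH$. Let
\[
\Psi_r(x)=-\log\gamma(B(x,r)),\qquad \nu_r=\int\gamma(\cdot\,|\,B(x,r))\,\gamma(dx).
\]
The density of $\nu_r$ with respect to $\gamma$, and the overlap of the two measures, are
\[
\rho_r(y)=\int_{B(y,r)}e^{\Psi_r}\,d\gamma,\qquad\omega(r)=\int\min(1,\rho_r)\,d\gamma .
\]
The next proposition relates $\omega$ to the growth of $\varphi$.

\begin{prop}\label{p3}
There is a convex nondecreasing function $F$ on $\R$ such that
\begin{equation}\label{Fphi}
\varphi(e^{-s})\le F(s)\le4\varphi(e^{-s}/2)+1,
\end{equation}
with the following properties.

(i) For each $a>0$ there exist $c,T>0$ such that, whenever $F$ is differentiable at $s$ and
$F(s)<aF'(s)$,
\begin{equation}\label{steep}
\omega(e^{-s})\le2\exp\Big(-\frac{(cF(s)-1)_+^2}{64F(s+T)}\Big).
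\end{equation}

(ii) If $\inf_{r\le1}\omega(r)>0$, there exists $C$ such that, whenever $t\ge1$ and
$t\ge s+2+\frac12\log F(s)$,
\begin{equation}\label{slow}
F(s-2)\le Ct\big(t+\sqrt{F(5t/4)}\big).
\end{equation}
\end{prop}

We shall first work with the projections \eqref{proj}. In the next three lemmas, the space is
$\R^n$, with the measure $\gamma_n$ and the norm $\|u\|=\|\sum_{k\le n}u_ke_k\|\le|u|$. The dual
norm is $\|\cdot\|_*$, and $\EE$ denotes integration with respect to $\gamma_n$. We keep the index
$n$ only on $\varphi_n$, $\omega_n$ and
\[
F_n(s)=\EE\Psi_r,\qquad r=e^{-s}.
\]
A change of variables gives
\begin{equation}\label{Lam}
\begin{split}
\Psi_r(x)&=\tfrac12|x|^2-\Lambda_r(x)+ns+\tfrac n2\log2\pi,\\
\Lambda_r(x)&=\log\int_{\|w\|\le1}e^{r\la x,w\ra-r^2|w|^2/2}\,dw .
\end{split}
\end{equation}
Put $\zeta=\nabla\Lambda_r$ and $\Sigma=\nabla^2\Lambda_r$. The measure $\gamma_n(\cdot\,|\,B(x,r))$
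has barycentre $\nabla\Psi_r(x)=x-\zeta(x)$ and covariance $\Sigma(x)$. In particular, $\zeta$ is
odd, $\|\zeta\|\le r$, and $0<\Sigma\le I$ by \eqref{conc}. The derivatives of $\Lambda_r$ in $x$
are bounded. Their first derivatives in $s$, as well as $\partial_s\Lambda_r$, grow at most linearly
in $x$, locally uniformly in $s$. This justifies the differentiations and integrations by parts
below. By Pr\'ekopa's theorem,
\[
\rho_r(y)=r^{-n}\int_{B(y,r)}e^{-\Lambda_r(x)}\,dx
\]
is log-concave, so Lemma \ref{a2} applies to $\nu_r$.

Since $\nabla^2\Psi_r\le I$, we have
$0\le\Psi_r(x-\nabla\Psi_r(x))\le\Psi_r(x)-\frac12|\nabla\Psi_r(x)|^2$. Thus
\begin{equation}\label{lip}
|\nabla\Psi_r|^2\le2\Psi_r,\quad\text{that is, $\sqrt{2\Psi_r}$ is $1$--Lipschitz.}
\end{equation}
Consider the following matrices, which are functions of $s$:
\[
\bar\Sigma=\EE\Sigma,\qquad S=\EE(\zeta\otimes\zeta),\qquad\Gamma=I-\int y\otimes y\,\nu_r(dy).
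\]

\begin{lemma}\label{l3}
We have
\begin{gather}
\bar\Sigma^2\le S\le\bar\Sigma,\qquad
\Gamma=\bar\Sigma-S\ge\tfrac12\bar\Sigma(I-\bar\Sigma),\label{m1}\\
F_n'=\tr(I-S)\ge0,\qquad F_n''\ge0,\qquad\|S'\|_{\rm op}\le2+2\sqrt{F_n''},\label{m2}\\
\varphi_n(r)\le F_n(s)\le4\varphi_n(r/2)+1.\label{m3}
\end{gather}
\end{lemma}

\begin{proof}
Gaussian integration by parts gives $\EE(x\otimes\zeta)=\bar\Sigma$. Hence
\[
\int y\otimes y\,d\nu_r=\bar\Sigma+\EE\big((x-\zeta)\otimes(x-\zeta)\big)=I-\bar\Sigma+S .
\]
For $h\in\R^n$, the variable $\la\zeta,h\ra$ is centred, has gradient $\Sigma h$, and its component
in the first Wiener chaos is $\la\bar\Sigma h,x\ra$. If $v$ is the variance of the remainder, then
\[
\la Sh,h\ra=|\bar\Sigma h|^2+v,\qquad
|\bar\Sigma h|^2+2v\le\EE|\Sigma h|^2\le\la\bar\Sigma h,h\ra .
\]
This proves \eqref{m1}.

Let $\cL=\Delta-\la x,\nabla\ra$. Differentiating \eqref{Lam}, we find
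$\partial_s\Lambda_r=\cL\Lambda_r+|\zeta|^2$. Consequently $F_n'=n-\EE|\zeta|^2$ and
$\partial_s\zeta=\cL\zeta+\zeta-2(I-\Sigma)\zeta$. For $|h|=1$ it follows that
\[
-\tfrac12\la S'h,h\ra=\big(\EE|\Sigma h|^2-\EE\la\zeta,h\ra^2\big)
+2\EE\big(\la\zeta,h\ra\la(I-\Sigma)\zeta,h\ra\big).
\]
The first bracket lies in $[0,1]$, by Poincar\'e's inequality. Summing over an orthonormal basis, we
obtain
\[
F_n''\ge4\EE\la(I-\Sigma)\zeta,\zeta\ra\ge4\EE|(I-\Sigma)\zeta|^2 .
\]
Since $\EE\la\zeta,h\ra^2\le1$, Schwarz's inequality now yields \eqref{m2}.

The lower bound in \eqref{m3} is Anderson's inequality. Let $U=\sqrt{2\Psi_r}$ and
$u=\sqrt{2\varphi_n(r/2)}$. Then $U\le u$ on $B(0,r/2)$, a set of measure $e^{-u^2/2}$. By
\eqref{conc} and \eqref{lip}, $\EE U\le2u$ and $2F_n(s)=\EE U^2\le4u^2+1$.
\end{proof}

If the barycentre were an orthogonal projection of $x$, as in \eqref{proj}, then $\Gamma$ would
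vanish. The next two lemmas exploit the eigenvalues of $\bar\Sigma$ which are far from both $0$ and
$1$.

\begin{lemma}\label{l4}
Let $a>0$, $\delta=e^{-1-8a}$, $T=\log(32/\delta)$ and $c=\delta/(16a)$. If $F_n(s)\le aF_n'(s)$,
then \eqref{steep} holds for $\omega_n$ and $F_n$.
\end{lemma}

\begin{proof}
The relative entropy of $\gamma_n(\cdot\,|\,B(x,r))$ with respect to $\gamma_n$ equals $\Psi_r(x)$.
Gaussian laws maximize entropy for a given covariance, so
$2\Psi_r\ge\tr\Sigma-n-\log\det\Sigma$. By Jensen's inequality, the eigenvalues $\sigma_k$ of
$\bar\Sigma$ satisfy
\[
\sum_k(\sigma_k-1-\log\sigma_k)\le2F_n(s)\le2aF_n'(s).
\]
The terms are nonnegative, and at least $8a$ when $\sigma_k\le\delta$. Hence at most $F_n'(s)/4$
eigenvalues lie in $]0,\delta]$. By \eqref{m1} and \eqref{m2},
$F_n'(s)\le\tr(I-\bar\Sigma^2)\le2\sum_k(1-\sigma_k)$. Therefore
\begin{equation}\label{trG}
\tr\Gamma\ge\frac\delta2\sum_{\sigma_k>\delta}(1-\sigma_k)\ge\frac\delta8F_n'(s).
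\end{equation}

Next, for $\|z\|\le\eta$ we have
$\rho_r(y+z)\le\rho^\eta(y):=\int_{B(y,r+\eta)}e^{\Psi_r}d\gamma_n$. Thus
$\|\nabla\rho_r\|_*\le\liminf_{\eta\to0}(\rho^\eta-\rho_r)/\eta$. Since
$\EE\rho^\eta=\EE\exp(\Psi_r-\Psi_{r+\eta})$, Fatou's lemma yields
\[
\EE\|\nabla\rho_r\|_*\le F_n'(s)/r .
\]
Let $r'=e^{-T}r$, and let $(O_t)$ be the Ornstein--Uhlenbeck semigroup. The Gaussian covariance
identity and the bound $\|\nabla\Lambda_{r'}\|\le r'$ give
\[
\Big|\int\Lambda_{r'}\,d\nu_r-\EE\Lambda_{r'}\Big|
=\Big|\int_0^\infty e^{-t}\,\EE\la\nabla\rho_r,O_t\nabla\Lambda_{r'}\ra\,dt\Big|
\le e^{-T}F_n'(s).
\]
Set $U=\sqrt{2\Psi_{r'}}$. By \eqref{Lam} and \eqref{trG},
\[
\EE U^2-\int U^2d\nu_r\ge\tr\Gamma-2e^{-T}F_n'(s)\ge\frac\delta{16}F_n'(s)\ge cF_n(s).
\]
As $\EE U^2=2F_n(s+T)$, the result follows from \eqref{lip} and Lemma \ref{a2}.
\end{proof}

\begin{lemma}\label{l5}
Let $t\ge1$, and assume that $\omega_n(e^{-s})\ge\omega_*>0$ for $s\in[0,t]$. Then the Euclidean
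unit ball is covered by at most $(7e^t)^d$ balls of radius $3e^{-t}$ for $\|\cdot\|$, where
\[
d\le2F_n(1)+C\big(t+\sqrt{F_n(5t/4)}\big)
\]
and $C$ depends only on $\omega_*$.
\end{lemma}

\begin{proof}
Let $m=m(s)$ be the number of eigenvalues of $S$ in $[\frac14,\frac12]$. By \eqref{m1} and the
min-max principle, $\bar\Sigma$ has at least $m$ eigenvalues in $[\frac14,\frac34]$. Let $\Pi$ be
the orthogonal projection on the span of $m$ corresponding eigenvectors, and $U(y)=|\Pi y|$. Then
$\EE U^2=m$ and $\EE U^2-\int U^2d\nu_r=\tr(\Pi\Gamma)\ge3m/32$. By Lemma \ref{a2}, $m(s)\le m_0$ on
$[0,t]$, with $m_0$ depending only on $\omega_*$.

Let $\chi$ be continuous, equal to $1$ on $[0,\frac14]$, equal to $0$ on $[\frac12,1]$ and affine in
between. Set $G(s)=\tr\chi(S(s))$. The ordered eigenvalues of $S$ are locally Lipschitz in $s$, with
speed at most $\|S'\|_{\rm op}$. Hence \eqref{m2} gives $|G'|\le8m_0(1+\sqrt{F_n''})$ a.e.\ on
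$[0,t]$. Moreover, $G(0)\le2F_n'(0)\le2F_n(1)$, and by convexity
\[
\int_0^t\sqrt{F_n''(s)}\,ds\le\sqrt{tF_n'(t)}\le2\sqrt{F_n(5t/4)} .
\]
Let $W$ be the span of the eigenvectors of $S(t)$ with eigenvalue at most $\frac14$. Then
$d=\dim W\le G(t)$ satisfies the announced bound.

Put $r=e^{-t}$. For $h\perp W$, we have $\frac14|h|^2\le\EE\la\zeta,h\ra^2\le r^2\|h\|_*^2$. If
$|u|\le1$, duality yields
\[
\inf_{w\in W}\|u-w\|=\sup\{\la u,h\ra:\ h\perp W,\ \|h\|_*\le1\}\le2r .
\]
A minimizer has norm at most $3$. By comparison of volumes, the ball of radius $3$ in $W$ is covered
by at most $(1+6/r)^d\le(7/r)^d$ balls of radius $r$. This ends the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p3}]
By Lemmas \ref{l3} and \ref{a3}, the functions $F_n$ are convex, nondecreasing and locally uniformly
bounded. Along a subsequence they converge locally uniformly to a function $F$ satisfying
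\eqref{Fphi}, and $F_n'\to F'$ wherever $F$ is differentiable. Part (i) follows from Lemmas \ref{l4}
and \ref{a3}.

To prove (ii), fix $s,t$ as in the statement. By Lemma \ref{a3}, for large $n$ the assumption of
Lemma \ref{l5} holds with $\omega_*=\frac12\inf_{r\le1}\omega(r)$. In $\R^n$, write
$x=\nabla\Psi_r(x)+\zeta(x)$ with $r=e^{-s}$. By \eqref{lip}, $|\nabla\Psi_r|\le2\sqrt{F_n(s)}$ on a
set of measure at least $\frac12$. By Lemma \ref{l5}, this set is covered by at most $(7e^t)^d$
balls of radius $e^{-s}+6e^{-t}\sqrt{F_n(s)}$. For large $n$ in the subsequence, this radius is at
most $2e^{-s}$. Anderson's inequality gives
\[
\varphi_n(2e^{-s})\le\log2+(t+2)d .
\]
We let $n\to\infty$ and use $F(s-2)\le4\varphi(2e^{-s})+1$, which follows from \eqref{Fphi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
(i) We first prove that $\inf_{r\le1}\omega(r)=0$. Suppose the contrary, and notice that
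$F(s)\to\infty$ as $s\to\infty$.

Assume that $\limsup_{s\to\infty}s^{-1}\log F(s)>1/a$ for some $a>0$. Call $s$ \emph{steep} if
$F'(s)$ exists and $F(s)<aF'(s)$. There are arbitrarily large steep points. By \eqref{steep}, every
large steep $s$ satisfies $F(s+T)\ge F(s)^{7/4}$. On the part of $[s,s+T]$ where $F\ge F(s)^{3/2}$,
the function $\log F$ therefore increases by at least $\frac14\log F(s)>T/a$, so this part contains
another steep point. By iteration, $F(s+kT)\ge F(s)^{(3/2)^k}$ for all $k$. In view of
\eqref{Fphi}, this contradicts the second condition in \eqref{hyp}.

Hence $\log F(s)=o(s)$. For large $s$ we may then apply \eqref{slow} with $s+2$ in place of $s$ and
$t=6s/5$. The function $\psi(s)=F(s)/s^2$ thus satisfies
\[
\psi(s)\le C_1+C_1\sqrt{\psi(3s/2)}
\]
for large $s$, with some $C_1\ge1$. By the first condition in \eqref{hyp}, $\psi(s_0)\ge8C_1^2$ for
some large $s_0$. Induction gives $\psi((3/2)^ks_0)\ge4C_1^2\,2^{2^k}$, which contradicts
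$\log F(s)=o(s)$.

The function $\omega$ is positive, and continuous by Lemma \ref{a3}. We can therefore choose
$r_j\to0$ with $\sum_j\omega(r_j)<\infty$. The sets $A_j=\{\rho_{r_j}\le1\}$ satisfy
$\gamma(A_j^c)+\nu_{r_j}(A_j)=\omega(r_j)$. For $j_0$ large, there is a compact set
$M\subset\bigcap_{j\ge j_0}A_j$ with $\gamma(M)>1-\varepsilon$. Then
\begin{equation}\label{M}
\int\gamma(M\,|\,B(x,r_j))\,\gamma(dx)\le\omega(r_j),\qquad j\ge j_0,
\end{equation}
and (i) follows by summing over $j$.

(ii) Now $F(s)\asymp\varphi(e^{-s})$. For some $T_0$ and all large $s$, $F(s)\ge2F(s-T_0)$, and by
convexity $F'(s)\ge F(s)/(2T_0)$ where the derivative exists. From \eqref{steep} and the continuity
of $\omega$, we obtain $c_0>0$ such that $\omega(r)\le2e^{-c_0\varphi(r)}$ for small $r$.

Theorem 2.1 of \cite{dl} states that $\limsup_{r\to0}\Psi_r(x)/\varphi(r/2)\le2$ a.e. Hence there is
a constant $C_0$ such that, for a.e.\ $x$, $\Psi_{r/2}(x)\le C_0\varphi(r)$ for small $r$. Fix
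$\eta\in\,]0,\frac12[$ with $8\eta C_0\le c_0$, and construct $M$ as above with $r_j=(1-\eta)^j$. By
\eqref{M} and the Borel--Cantelli lemma, for a.e.\ $x$ and large $j$,
\[
\gamma(M\,|\,B(x,r_j))\le e^{-c_0\varphi(r_j)/2}.
\]
Since $\gamma$ is log-concave, $r\mapsto\Psi_r(x)$ is convex. For $r\in[r_{j+1},r_j]$ this gives
\[
\Psi_r(x)-\Psi_{r_j}(x)\le2\eta\Psi_{r_j/2}(x)\le c_0\varphi(r_j)/4 .
\]
Consequently $\gamma(M\,|\,B(x,r))\le e^{-c_0\varphi(r_j)/4}$, which tends to $0$.
\end{proof}

\section{Appendix}

The first lemma is the hypercontractive estimate used to remove a block of constraints. Its proof
follows the tensorization argument of Bonami \cite{bo}.

\begin{lemma}\label{a1}
Let $n$ be larger than a suitable absolute constant, $L=\sqrt{\log n}$, $R\ge1.9L$ and $m\le n$. For
every $f\in L^2(\gamma_m)$, the set of $x\in[-\frac32L,\frac32L]^m$ such that
\[
\int f(y)\,\gamma_m\big(dy\,|\,x+[-R,R]^m\big)>4\|f\|_2
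\]
has $\gamma_m$--measure at most $2^{-q}$, where $q=n^{1/20}$.
\end{lemma}

\begin{proof}
We start in dimension one. Let $Tf(x)$ be the $\gamma_1$--average of $f$ over $[x-R,x+R]$ if
$|x|\le\frac32L$, and over $\R$ otherwise. Set $\epsilon(x)=\gamma_1\{y:|y-x|>R\}$. Then
$\epsilon(x)\le2n^{-0.08}\le\frac12$ for $|x|\le\frac32L$. If $G_0,G_1,G_2$ are independent standard
Gaussian variables,
\begin{align*}
\|\epsilon\|_2^2&=P(|G_1-G_0|>R,\ |G_2-G_0|>R)\\
&\le P(|G_1+G_2-2G_0|>2R)+P(|G_1-G_2|>2R)\le4e^{-R^2/3}\le4n^{-1.2}.
\end{align*}
Write $f=a+g$, with $a$ constant and $g$ centred. For every $x$,
\[
|Tg(x)|\le2\cdot1_{\{|x|\le3L/2\}}\int_{|y-x|>R}|g|\,d\gamma_1 .
\]
Hence, with $\kappa=2\|\epsilon\|_2$,
\[
\|Tg\|_\infty^2\le8n^{-0.08}\|g\|_2^2,\qquad\Big|\int Tg\,d\gamma_1\Big|\le\kappa\|g\|_2 .
\]
A centred variable $Z$ with $|Z|\le b$ is dominated in the convex order by a symmetric variable with
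values $\pm b$. Bonami's two-point inequality therefore gives $\|c+Z\|_q^2\le c^2+(q-1)b^2$ for
$c\in\R$ and $q\ge2$. We take $Z=Tg-\int Tg\,d\gamma_1$ and $b=2\|Tg\|_\infty$. For large $n$ we
have $qb^2\le\frac12\|g\|_2^2$, so that
\[
\|Tf\|_q^2\le\big(|a|+\kappa\|g\|_2\big)^2+\tfrac12\|g\|_2^2\le(1+2\kappa^2)\|f\|_2^2 .
\]
By Minkowski's integral inequality, the norm of $T^{\otimes m}$ from $L^2(\gamma_m)$ to
$L^q(\gamma_m)$ is at most $(1+32n^{-1.2})^{n/2}\le2$. We conclude by Markov's inequality.
\end{proof}

The next lemma turns a loss of second moment into a bound on the overlap.

\begin{lemma}\label{a2}
Let $\nu=\rho\gamma_n$ be a probability with $\rho$ log-concave. Let $U\ge0$ be $1$--Lipschitz and
not identically zero, and set $D=\int U^2d\gamma_n-\int U^2d\nu$. Then
\[
\int\min(1,\rho)\,d\gamma_n\le2\exp\Big(-\frac{(D-1)_+^2}{32\int U^2d\gamma_n}\Big).
\]
\end{lemma}

\begin{proof}
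We may assume that $D>1$. Let $a$ and $b$ be the means of $U$ under $\gamma_n$ and $\nu$. By
Poincar\'e's inequality, $a^2-b^2\ge D-1$, whence $a-b\ge(D-1)/(2a)$. Owing to \eqref{conc}, the
left-hand side is at most
\[
\gamma_n\big(U\le\tfrac{a+b}2\big)+\nu\big(U>\tfrac{a+b}2\big)\le2e^{-(a-b)^2/8}.
\]
Since $a^2\le\int U^2d\gamma_n$, the lemma follows.
\end{proof}

We end with the passage from the projections to the whole space.

\begin{lemma}\label{a3}
The function $\omega$ is continuous on $]0,\infty[$, and $\omega_n\to\omega$ locally uniformly.
Moreover, $\varphi_n(r)\to\varphi(r)$ for every $r>0$.
\end{lemma}

\begin{proof}
The function $r\mapsto\gamma(B(0,r))$ is positive and log-concave on $]0,\infty[$, hence continuous.
Thus spheres centred at $0$ are $\gamma$--null, which gives the last assertion. It also gives
$(\gamma\otimes\gamma)(\|x-y\|=r)=0$, because $(x-y)/\sqrt2$ has law $\gamma$.

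Let $r_n\to r>0$. By dominated convergence in the denominator,
\[
\frac{1_{\{\|x(n)-y(n)\|\le r_n\}}}{\gamma\{w:\|x(n)-w(n)\|\le r_n\}}
\longrightarrow\frac{1_{\{\|x-y\|\le r\}}}{\gamma(B(x,r))}
\qquad\gamma\otimes\gamma\text{--a.e.}
\]
These functions are probability densities, so they converge in $L^1$ by Scheff\'e's lemma.
Integrating in $x$, we deduce that $\omega_n(r_n)\to\omega(r)$. The same argument without
projections shows that $\omega(r_n)\to\omega(r)$.
\end{proof}

\end{document}
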